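\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\HH{\mathbb H}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\coh{\operatorname{H}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Br{\operatorname{Br}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Spec{\operatorname{Spec}}
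\newcommand\Sha{\operatorname{Sha}}
\newcommand\dSel{\mathfrak{Sel}}
\newcommand\dSha{\mathfrak{Sha}}
\newcommand\hg{h_{\mathrm{geo}}}
\newcommand\hhg{\hat h_{\mathrm{geo}}}
\newcommand\lra{\longrightarrow}

\begin{document}

\title[Kummer classes and the discrete Shafarevich--Tate group]{Kummer classes in families of abelian varieties and the discrete Shafarevich--Tate group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note concerns an abelian scheme $A$ over a curve defined over a finitely generated field of characteristic zero, and those cohomology classes of its Tate module which specialise at every closed point to the Kummer class of a rational point. Sa\"idi and Tamagawa conjectured that every such class comes from a section of $A$; that is, that the discrete Shafarevich--Tate group of $A$ vanishes. They proved this for isotrivial $A$, and under a finiteness hypothesis on the usual Shafarevich--Tate group. We prove the conjecture in general. It follows that Grothendieck's section conjecture for projective curves over finitely generated fields is equivalent to its special case over number fields.
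\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a finitely generated extension of $\Q$ and let $C$ be a smooth geometrically connected curve over $k$, not necessarily proper, with function field $K$. Let $A\to C$ be an abelian scheme and let $TA=\prod_pT_pA$ be its Tate module. Kummer theory gives injective maps
\begin{equation*}
\kappa\colon A(K)\lra \coh^1(\pi_1(C),TA),\qquad \kappa\colon A_b(k(b))\lra\coh^1(k(b),TA_b),
\end{equation*}
where $b$ runs over the closed points of $C$. A class $c\in\coh^1(\pi_1(C),TA)$ has a specialisation $c_b$ at each $b$. Following Sa\"idi and Tamagawa \cite{ST}, define the \emph{discrete Selmer group} and the \emph{discrete Shafarevich--Tate group} by
\begin{align*}
\dSel(A)&:=\{c\in\coh^1(\pi_1(C),TA)\mid c_b\in\kappa(A_b(k(b)))\text{ for all }b\},\\
\dSha(A)&:=\dSel(A)/\kappa(A(K)).
\end{align*}
(In \cite{ST} the classes are also required to lie in the profinite Selmer group of $A$. We shall not use that condition.) An element of $\dSel(A)$ thus singles out a rational point $P_b$ in every closed fibre. Conjecture E of \cite{ST} predicts that $\dSha(A)=0$, so that these points always lie on an algebraic section.

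It is shown in \cite{ST} that $\dSha(A)$ is free of finite rank, and that it vanishes if the $\ell$-primary part of the usual Shafarevich--Tate group $\Sha(A)$ is finite for some $\ell$. This finiteness is closely related to Tate's conjecture for divisors. It is established in \cite{ST} when $A$ is isotrivial; see \cite{HS} for finiteness results on other constant commutative groups. For a non-isotrivial family one has to produce an algebraic section from cohomological data, and the definition puts no bound on the heights of the points $P_b$.

The main result of this paper is the conjecture in full.

\begin{theorem*}[cf.\ Theorem \ref{thm: main}]
For every abelian scheme $A\to C$ as above, $\dSha(A)=0$.
\end{theorem*}

The essential case is that of a number field. In \S\ref{sec: Selmer} we reduce it to a statement about a single prime $p$ and a Jacobian over an open subset of the affine line over $\Q$. For $n$ a power of $p$, the reduction of $c$ modulo $n$ defines an $n$-covering
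\begin{equation*}
\pi\colon X_n\lra A,
\end{equation*}
and we have to bound the order of the torsor $X_n$ independently of $n$. The points $P_b$ lift to $X_n$, and under a trivialisation of $X_n$ the lifts become $n$-th division points of $P_b$. Their canonical heights are therefore small on any fixed finite set of fibres, once $n$ is large. Using a theorem of Bright and Newton \cite{BN} we show that, after multiplying $c$ by a fixed integer, the lifts over a suitable finite set also lie on one $p$-adic analytic section. In \S\ref{sec: number fields} we prove that these two properties force $X_n$ to have a multisection of bounded degree.

The auxiliary construction follows Schneider's method \cite{Sch}. It is related to the work of Bombieri and Pila \cite{BP} on rational points of analytic curves, and to the proofs of isogeny theorems by algebraisation due to Chudnovsky--Chudnovsky \cite{CC} and Bost \cite{Bos}. As in \cite{Bos}, we filter by order of vanishing and only estimate leading coefficients. The point here is that the estimates are uniform in a tower of covers of unbounded degree which may be wildly ramified at $p$. Fields of positive transcendence degree are treated in \S\ref{sec: trdeg} by Hodge theory.

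The conjecture was motivated by anabelian geometry, and \S\ref{sec: section} contains the application anticipated in the introduction of \cite{ST}.

\begin{theorem*}[cf.\ Theorem \ref{thm: section}]
If the section conjecture holds for all smooth projective curves of genus at least $2$ over number fields, then it holds for all such curves over finitely generated extensions of $\Q$.
\end{theorem*}

Sa\"idi \cite{Sai} obtained this reduction assuming the finiteness of certain Shafarevich--Tate groups, and with no such assumption for curves that descend to a number field. Bresciani \cite{Bre} obtained it for a wider class of curves, including the hyperelliptic ones, and in general under the weak Bombieri--Lang conjecture.

\section{The discrete Selmer group of $A$}\label{sec: Selmer}

We first recall what we need from \cite{ST} and show that one prime is enough. We then put the number field case in a convenient form, and construct the $p$-adic sections used in \S\ref{sec: number fields}.

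\subsection{Kummer classes and coverings}
The groups $A(K)$ and $A_b(k(b))$ are finitely generated by the Lang--N\'eron theorem. For each prime $p$ there is an exact sequence
\begin{equation}\label{eq: Kummer}
0\lra A(K)\otimes\Z_p\lra\coh^1(K,T_pA)\lra T_p\coh^1(K,A)\lra0,
\end{equation}
whose last term is torsion free. We use the following two facts.
\begin{enumerate}
\item If $A_K$ extends to an abelian scheme over a smooth variety $W$ with function field $K$, defined over a finitely generated field, then $\coh^1(\pi_1(W),T_pA)=\coh^1(K,T_pA)$ \cite[Lemma 1.1 (iii)]{ST}.
\item For each $p$ there is a closed point $b$ of $C$ such that $\coh^1(\pi_1(C),T_pA)\to\coh^1(k(b),T_pA_b)$ is injective \cite[Proposition 1.2]{ST}.
\end{enumerate}

Call a class in $\coh^1(\pi_1(C),T_pA)$ \emph{discrete} if its specialisation at every closed point $b$ is the Kummer class of an element of $A_b(k(b))$. Consider the statement
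\begin{equation*}
\mathrm{D}(A,p)\colon\qquad\text{every discrete class in $\coh^1(\pi_1(C),T_pA)$ lies in $A(K)\otimes\Z_p$.}
\end{equation*}

\begin{lemma}\label{lem: one prime}
If $\mathrm{D}(A,p)$ holds for one prime $p$, then $\dSha(A)=0$.
\end{lemma}
\begin{proof}
Let $c=(c_\ell)_\ell\in\dSel(A)$, with associated points $P_b$, and choose $b$ as in (2) for the prime $p$. Since $c_p\in A(K)\otimes\Z_p$, the image of $P_b$ in the finitely generated group $\operatorname{coker}(A(K)\to A_b(k(b)))$ is torsion. Thus $eP_b=P(b)$ for some $e\geq1$ and $P\in A(K)$. By the choice of $b$, the class $c':=ec-\kappa(P)\in\dSel(A)$ has $c'_p=0$.

Hence all the points associated to $c'$ are torsion. Applying (2) to each $\ell$, we see that each $c'_\ell$ is torsion. By \eqref{eq: Kummer} it lies in $A(K)[\ell^\infty]$, and so $c'\in\kappa(A(K)_{\mathrm{tors}})$. Therefore $ec\in\kappa(A(K))$. Now \eqref{eq: Kummer} gives $c\in A(K)\otimes\hat\Z$, and $(A(K)\otimes\hat\Z)/A(K)$ is torsion free.
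\end{proof}

A class in $\coh^1(C,A[n])$ defines an \emph{$n$-covering}: an $A$-torsor $X$ over $C$ with a morphism $\pi\colon X\to A$ such that $\pi(x+P)=\pi(x)+nP$. The class $[X]\in\coh^1(K,A)$ is the image of the given class. If the latter specialises at $b$ to the Kummer class of $P_b$ then, with a suitable sign convention, $P_b=\pi(x)$ for some $x\in X_b(k(b))$.

If $X'$ is the $n$-covering attached to a class and $X$ is the one attached to $m$ times that class, there is a morphism $\mu\colon X'\to X$ with
\begin{equation}\label{eq: pushout}
\mu(x+P)=\mu(x)+mP,\qquad \pi(\mu(x))=m\,\pi'(x).
\end{equation}

\subsection{Jacobians over the affine line}
Put $F:=\Q(t)$. In the number field case we will work under the following assumption.

\begin{assumption}\label{ass: Jacobian}
There is $\Delta\in\Z[t]$ with $\Delta(0)\neq0$ such that the base curve is the generic fibre $U$ of $\cU:=\Spec\Z[t][1/\Delta]$. The scheme $A$ is the restriction to $U$ of the Jacobian $\cA$ of a smooth projective curve $\cD\to\cU$ with geometrically connected fibres and a section. There is a closed embedding $\cA\subset\PP^r_\cU$ for which $\cO(1)$ is symmetric on the fibres.
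\end{assumption}

\begin{lemma}\label{lem: reduction}
Suppose that $\mathrm{D}(A,p)$ holds for all but finitely many $p$ whenever $A$ satisfies Assumption \ref{ass: Jacobian}. Then the same is true for every abelian scheme over a curve over a number field.
\end{lemma}
\begin{proof}
We may shrink the base freely, since discrete classes stay discrete. So we may suppose that there is a finite \'etale map from $C$ to an open subset $U$ of the affine line over $\Q$. Shapiro's lemma identifies the cohomology of $T_pA$ with that of the Tate module of the Weil restriction of $A$ to $U$, compatibly with specialisations and Kummer maps. Hence we may suppose that $C=U$, and that $A\ne0$.

A general curve section of $A_F$ through the origin is smooth and generates $A_F$ (cf.\ \cite[Theorem 10.1]{Mil}). If $J$ is its Jacobian, there are homomorphisms $A_F\to J\to A_F$ whose composite is multiplication by a nonzero integer. The last term of \eqref{eq: Kummer} being torsion free, $\mathrm{D}(J,p)$ implies $\mathrm{D}(A,p)$. It remains to spread out and to translate $t$ by an integer.
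\end{proof}

\subsection{Sections over a $p$-adic disc}
From now until Theorem \ref{thm: number fields} we impose Assumption \ref{ass: Jacobian} and fix a prime $p\nmid\Delta(0)$. Put $\Lambda:=\Z_p[[t]]$. As $\Delta$ is a unit in $\Lambda$, there is a morphism $\Spec\Lambda\to\cU$. Line bundles on open subsets of the regular scheme $\cD_\Lambda$ extend, so
\begin{equation}\label{eq: extension}
\cA(\Lambda)=A(\Lambda[1/p]).
\end{equation}

We need the following consequence of \cite[Theorem A (1)]{BN} and of purity for the Brauer group \cite{Ces}; the proper case is due to Saito and Sato \cite{SS}. \emph{Let $\mathcal X$ be a smooth $\Z_p$-scheme of finite type with geometrically irreducible fibres. If $\beta\in\Br(\mathcal X_{\Q_p})$ evaluates to zero on $\mathcal X(\cO_E)$ for every finite extension $E/\Q_p$, then $\beta\in\Br(\mathcal X)$.}

\begin{proposition}\label{prop: local section}
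Let $X$ be an $A$-torsor over $U$ such that $X_b(k(b))\neq\emptyset$ for every closed point $b$ of $U$. Then $X(\Lambda[1/p])\neq\emptyset$.
\end{proposition}
\begin{proof}
For a $\cU$-scheme $S$, the section of $\cD$ splits both the degree map on $\Pic_{\cD_S/S}$ and the Leray spectral sequence of $\mathbb G_m$ in low degrees. This gives an injection
\begin{equation*}
\coh^1(S,\cA)\lra\coh^2(\cD_S,\mathbb G_m)
\end{equation*}
which is functorial in $S$. Let $\beta\in\Br(\cD_U)$ be the image of $X$. It vanishes on every closed fibre of $\cD_U\to U$, hence at every algebraic point of $\cD_U$. For $E/\Q_p$ finite, algebraic points are dense in $\cD_U(E)$ and the evaluation of $\beta$ is locally constant. So $\beta$ vanishes on $\cD_U(E)$, and therefore extends to $\cD\otimes\Z_p$.

Its restriction to $\cD_\Lambda$ is the class of an Azumaya algebra, by Gabber's theorem. This algebra splits on the closed fibre, which is a smooth projective curve over $\F_p$. A splitting module lifts to all infinitesimal thickenings, because the obstructions lie in coherent $\coh^2$ of a curve, and it algebraises by Grothendieck's existence theorem. Thus $\beta$ vanishes on $\cD_\Lambda$, and $X$ is trivial over $\Lambda[1/p]$.
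\end{proof}

\begin{lemma}\label{lem: interpolation}
For distinct $b_1,\dots,b_M\in p\Z$, the evaluation map $\cA(\Lambda)\to\prod_iA_{b_i}(\Q_p)$ has finite cokernel.
\end{lemma}
\begin{proof}
The ring $\Lambda':=\Lambda/\prod_i(t-b_i)$ is an order in $\Z_p^M$, so it contains $p^e\Z_p^M$ for some $e\ge1$. By smoothness $\cA(\Lambda)\to\cA(\Lambda')$ is onto. Finally, $\cA(\Lambda')$ contains all points of $\cA(\Z_p^M)=\prod_iA_{b_i}(\Q_p)$ which are trivial modulo $p^e$.
\end{proof}

\section{Algebraicity of discrete classes over number fields}\label{sec: number fields}

We keep the notation of the previous section. We write $\hat h$ for the canonical height attached to $\cO(1)$ on the closed fibres of $A$. Most of this section is devoted to the following uniform bound.

\begin{proposition}\label{prop: index}
There are positive integers $M$, $a$ and $\nu_0$, depending only on $A$ and $p$, with the following property. Put $b_i:=ip^a$ for $1\leq i\leq M$. Let $n$ be a power of $p$, let $\pi\colon X\to A$ be an $n$-covering over $U$, and let $x_i\in X_{b_i}(\Q)$ be points such that
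\begin{enumerate}
\item $\hat h(\pi(x_i))\leq n^2$ for all $i$;
\item there is $\sigma\in X(\Lambda[1/p])$ with $\sigma(b_i)=x_i$ for all $i$.
\end{enumerate}
Then $X_F$ has a closed point of degree at most $\nu_0$.
\end{proposition}

\subsection{The splitting cover}
Let $g$ be the relative dimension of $A$. Choose a prime $q>r$ not dividing $p\cdot\#\GL_{2g}(\F_p)$, and put
\begin{equation*}
\theta:=2^{1/q},\qquad F_1:=F(\theta,A[p]).
\end{equation*}
Let $f\in\Z[t][z]$ be the monic minimal polynomial of a primitive element of $F_1/F$ which is integral over $\Z[t]$, and put $\Delta_1:=\Delta\cdot\operatorname{disc}(f)$. For the moment $M$ and $a$ are arbitrary positive integers subject to
\begin{equation}\label{eq: a}
p^a\geq M,\qquad p^a>1+|\lambda|\ \text{ for every complex root $\lambda$ of $\Delta_1$},
\end{equation}
and $X$, $x_i$, $\sigma$ are as in Proposition \ref{prop: index}.

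Choose $o\in X(\bar F)$ with $\pi(o)=0$, and put $F_X:=F_1(A[n],o)$ and $\delta:=[F_X:F]$. The extension $F_X/F_1$ is Galois, and its group is a $p$-group. The normalisation $Y$ of $U$ in $F_X$ is finite \'etale over $U$, and there is an isomorphism
\begin{equation*}
\iota\colon X_Y\lra A_Y,\qquad x\longmapsto x-o.
\end{equation*}
Let $R$ be the integral closure of $\Z[t]$ in $F_X$.

\begin{lemma}\label{lem: radius}
Let $\ell\neq p$ be a prime and $y\in Y_{b_i}(\C_\ell)$. In the expansion at $y$ of an element of $R$, the coefficient of $(t-b_i)^u$ has absolute value at most $|\Delta_1(b_i)|_\ell^{-2u}$.
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the Tate algebra over $\C_\ell$ of a disc $|t-b_i|\leq\rho$, with $\rho\in|\C_\ell^\times|$ and $\rho<|\Delta_1(b_i)|_\ell^2$. Then $\Delta_1$ is a unit in $\mathcal T$, and by Hensel's lemma every root of $f(b_i,z)$ extends to a root of $f$ in $\mathcal T$. The ring $\mathcal T$ is principal and its units are $p$-th powers, so every torsor over it under a finite $p$-group is trivial. Hence $y$ extends to a $\mathcal T$-point of $Y$. Elements of $R$ are integral over $\Z[t]$, so they map to elements of norm at most $1$, whose $u$-th coefficient is bounded by $\rho^{-u}$. Let $\rho$ tend to $|\Delta_1(b_i)|_\ell^2$.
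\end{proof}

For a point $y$ of $Y$ above $b_i$, put
\begin{equation*}
Q(y):=x_i-o(y),\qquad\text{so that}\qquad nQ(y)=\pi(x_i)\in A_{b_i}(\Q).
\end{equation*}
The point $Q(y)$ is defined over a number field of degree prime to $q$, over which every conjugate of $\theta$ has degree $q>r$. Thus, if $Z_0,\dots,Z_r$ are the coordinates of $\PP^r$, the form
\begin{equation*}
Z_0':=Z_0+\theta Z_1+\dots+\theta^rZ_r
\end{equation*}
does not vanish at $Q(y)$; here $\theta$ is viewed as a function on $Y$. Over $Y$ we shall always use the coordinates $(Z_0':Z_1:\dots:Z_r)$. In them
\begin{equation*}
Q(y)=(1:\varphi_1(y):\dots:\varphi_r(y)),
\end{equation*}
where the $\varphi_k$ are regular functions on the finite $\Q$-scheme $\bigcup_iY_{b_i}$.

Let $y$ be a closed point of $Y_{b_i}$ with residue field $E$. For a place $w$ of $E$ above a place $v$ of $\Q$, let $|\cdot|_w$ extend the usual $|\cdot|_v$, and put
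\begin{equation*}
d_w:=[E_w:\Q_v]/[E:\Q],\qquad H_w:=\max(1,|\varphi_1(y)|_w,\dots,|\varphi_r(y)|_w).
\end{equation*}
By hypothesis $\hat h(Q(y))\leq1$. On the fibre $A_b$, the canonical and the projective height differ by $O(1+h(b))$, with an implied constant depending only on the family \cite[Theorem A]{Sil}. Therefore
\begin{equation}\label{eq: height}
\sum_wd_w\log H_w\leq\gamma_0(1+\log b_i),
\end{equation}
where $\gamma_0$ depends only on $A$ and $p$.

\subsection{Estimates for leading coefficients}
Fix a basis $e_1,\dots,e_\delta$ of $F_X/F$ contained in $R$. Let $L$ and $T$ be positive integers. The parameter $T$ will be chosen last, and ``$T$ large'' means large in terms of all other data, including $X$. Let $\cP\subset R[z]$ be the free $\Z$-module with basis
\begin{equation*}
t^ue_lz^j\qquad(0\leq u,j\leq LT,\quad 1\leq l\leq\delta),
\end{equation*}
and let $\|s\|$ be the largest absolute value of a coordinate of $s\in\cP$.

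Fix $k\in\{1,\dots,r\}$. Since $Y\to U$ is \'etale, each $s\in\cP$ has an expansion
\begin{equation*}
s=\sum_{u,j\geq0}s^{(i)}_{u,j}\,(t-b_i)^u(z-\varphi_k)^j,\qquad s^{(i)}_{u,j}\in\cO(Y_{b_i}).
\end{equation*}
We order the pairs $(u,j)$ first by $u+j$ and then by $u$. We say that $s$ has \emph{order at least $T'$ above $b_i$} if $s^{(i)}_{u,j}=0$ whenever $u+j<T'$. This is a condition at all points of the fibre simultaneously.

\begin{lemma}\label{lem: estimates}
There is $\gamma>0$, depending only on $A$ and $p$, such that the following holds for $T$ large. For every $i$ and every closed point $y$ of $Y_{b_i}$, there are real numbers $B_w\geq1$, almost all equal to $1$, with
\begin{equation}\label{eq: total}
\sum_wd_w\log B_w\leq\gamma aLT,
\end{equation}
and with the following properties. Let $s\in\cP$ and $u+j<T$, and suppose that $s^{(i)}_{u',j'}=0$ in $\cO(Y_{b_i})$ for all pairs $(u',j')$ preceding $(u,j)$.
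\begin{enumerate}
\item We have $|s^{(i)}_{u,j}(y)|_w\leq\|s\|B_w$ for $w$ archimedean, and $|s^{(i)}_{u,j}(y)|_w\leq B_w$ for $w$ finite.
\item If moreover $s$ has order at least $T$ above $b_1,\dots,b_N$ for some $N<i$, then
\begin{equation*}
|s^{(i)}_{u,j}(y)|_w\leq B_w\,p^{-aN(T-j)}\qquad\text{for all }w\mid p.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be archimedean. By \eqref{eq: a}, the closed unit disc around $b_i$ lies in $U(\C)$, so $Y$ splits over it. Let $\gamma_X\geq1$ bound the $e_l$ on the preimages of these $M$ discs. By Cauchy's inequality we can take
\begin{equation*}
B_w:=\gamma_X\,\delta\,(LT+1)^2\bigl(2(b_i+1)H_w\bigr)^{LT}.
\end{equation*}
For $w\mid\ell\neq p$, Lemma \ref{lem: radius} allows us to take $B_w:=|\Delta_1(b_i)|_\ell^{-2T}H_w^{LT}$. For $w\mid p$ we put $B_w:=H_w^{LT}$. We have $\log b_i\leq2a\log p$, and the factor $\gamma_X\delta(LT+1)^2$ is at most $e^T$ for $T$ large. Hence \eqref{eq: total} follows from \eqref{eq: height}.

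It remains to prove the bounds for $w\mid p$. Let $\cO$ be the integral closure of $\Lambda$ in the finite \'etale $\Lambda[1/p]$-algebra $\cO(Y)\otimes_{\cO(U)}\Lambda[1/p]$. It is a finite product of normal local domains, each finite over $\Lambda$, and it receives a map from $R$. The point $\iota\sigma\in A(\cO[1/p])$ satisfies $n\cdot\iota\sigma=\pi\sigma$, and $\pi\sigma\in\cA(\Lambda)$ by \eqref{eq: extension}. Multiplication by $n$ is a finite morphism, so $\iota\sigma\in\cA(\cO)$. We can thus write
\begin{equation*}
\iota\sigma=(\xi_0:\dots:\xi_r),
\end{equation*}
where the $\xi_l\in\cO$ generate the unit ideal. At a $\bar\Q_p$-point of $Y$ above any of $b_1,\dots,b_M$, this section takes the value $Q$. In particular $\xi_0$ does not vanish at these points, and at the point defined by $(y,w)$ we have $|\xi_0|=H_w^{-1}$.

Let $s^h(z_0,z_1):=z_0^{LT}s(z_1/z_0)$, and define $S_j\in\cO$ by $s^h(\xi_0,\xi_k+x)=\sum_jS_jx^j$. In the completed local ring at each of the above points,
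\begin{equation}\label{eq: new coordinate}
s=\sum_j\xi_0^{\,j-LT}S_j\,\zeta^j,\qquad \zeta:=z-\xi_k/\xi_0.
\end{equation}
Above $b_i$, the coordinates $\zeta$ and $z-\varphi_k$ differ by a power series in $t-b_i$ without constant term. So $(t-b_i)^{u'}(z-\varphi_k)^{j'}$ equals $(t-b_i)^{u'}\zeta^{j'}$ plus later monomials in $t-b_i$ and $\zeta$. The hypothesis on $s$ now gives
\begin{equation}\label{eq: leading}
\xi_0^{\,j-LT}S_j=s^{(i)}_{u,j}\,(t-b_i)^u+O\bigl((t-b_i)^{u+1}\bigr)
\end{equation}
at \emph{every} point above $b_i$. In case (2), formula \eqref{eq: new coordinate} also shows that $S_j$ vanishes to order at least $T-j$ at every point above $b_1,\dots,b_N$. Taking $N=0$ in case (1), we get
\begin{equation*}
S_j=(t-b_i)^u\prod_{l=1}^N(t-b_l)^{T-j}\cdot S',\qquad S'\in\cO[1/p].
\end{equation*}
The height one primes of $\cO$ containing $p$ lie above $p\Lambda$, so they contain none of the elements $t-b_l$. Since $\cO$ is normal, it follows that $S'\in\cO$. Evaluating at $(y,w)$, and using \eqref{eq: leading} and $|b_i-b_l|_p\leq p^{-a}$, we obtain both bounds.
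\end{proof}

\begin{remark}
The analogue of Lemma \ref{lem: radius} fails at $p$, where the radius of a disc over which $Y$ splits may tend to $0$ as $n$ grows. The argument above avoids this loss by treating a whole fibre of $Y$ at once.
\end{remark}

\subsection{Auxiliary polynomials}
Fix a positive multiple $L$ of $3$ with $L\log p>12\gamma$, and put $N:=L^2/3$. Then
\begin{equation}\label{eq: N}
N\log p>4\gamma L.
\end{equation}
The integers $L$ and $N$ depend only on $A$ and $p$. We suppose from now on that $M>N$.

\begin{lemma}\label{lem: auxiliary}
For $T$ large there is a nonzero $s\in\cP$ of order at least $T/2$ above each of $b_1,\dots,b_M$.
\end{lemma}
\begin{proof}
Put $\Theta:=\exp(\gamma aLT)$. There are at least $\Theta^{\delta L^2T^2}=\Theta^{3\delta NT^2}$ elements of $\cP$ whose coordinates lie in $[0,\Theta]$. We go through the linear maps $s\mapsto s^{(i)}_{u,j}$ with $i\leq N$ and $u+j<T$, in increasing order of $(u,j)$ for each $i$. At each step we retain a largest subset on which the current map is constant. There are at most $NT^2$ steps.

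At any step, the difference of two elements retained so far satisfies the hypothesis of Lemma \ref{lem: estimates} and has norm at most $\Theta$. In a number field $E$, the number of $\beta$ with $|\beta|_w\leq B'_w$ for all $w$, where all $B'_w\geq1$, is $O_E\bigl(\prod_w(B'_w)^{d_w[E:\Q]}\bigr)$ \cite[Ch.~V, \S1]{Lan}. The degrees of the closed points of $Y_{b_i}$ add up to $\delta$. So the current map takes at most $\gamma'_X\Theta^{2\delta}$ values, with $\gamma'_X$ independent of $T$.

Thus at least $(\Theta^\delta/\gamma'_X)^{NT^2}>1$ elements survive. The difference of two of them is a nonzero $s\in\cP$ with $\|s\|\leq\Theta$, of order at least $T$ above $b_1,\dots,b_N$.

Suppose that for some $i>N$ the first nonzero coefficient $s^{(i)}_{u,j}$ has $u+j<T/2$. Choose a closed point $y$ at which it does not vanish. The product formula and Lemma \ref{lem: estimates} give
\begin{equation*}
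0=\sum_wd_w\log|s^{(i)}_{u,j}(y)|_w\leq2\gamma aLT-\tfrac12aNT\log p,
\end{equation*}
which contradicts \eqref{eq: N}.
\end{proof}

\subsection{A multisection of bounded degree}
We now pass to heights over the function field. Let $F'/F$ be a finite Galois extension containing $F_X$, and let $Y'$ be the smooth projective curve over $\Q$ with function field $F'$. For $y\in Y'(\bar\Q)$, with ramification index $\epsilon_y$ over $\PP^1$, put $v_y:=\operatorname{ord}_y/\epsilon_y$, and give $y$ the mass $\epsilon_y/[F':F]$. Every fibre of $Y'(\bar\Q)\to\PP^1(\bar\Q)$ then has mass one, $\Gal(F'/F)$ preserves the measure, and $\int v_y(\alpha)=0$ for $\alpha\in(F')^\times$. The geometric height
\begin{equation*}
\hg(\alpha_0:\dots:\alpha_r):=-\int\min_lv_y(\alpha_l)
\end{equation*}
is independent of $F'$. It is invariant under $\Gal(\bar F/F)$ and under constant changes of coordinates. We put $\hg(\alpha):=\hg(1:\alpha)$, and we let $\hhg$ be the associated canonical height on $A(\bar F)$.

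Choose $\gamma_1\geq1$ such that $|\hhg-\hg|\leq\gamma_1$ on $A(\bar F)$, and such that $A\subset\PP^r_U$ is cut out by forms over $\Q[t]$ of degree at most $\gamma_1$ both in $t$ and in the projective coordinates. Put
\begin{equation*}
\eta:=\tfrac12(8L)^{-r},\qquad h_0:=16rL+2\gamma_1,\qquad \nu_0:=2\eta^{-2}.
\end{equation*}
We finally fix $M>N$ with
\begin{equation}\label{eq: M}
\eta^2M\geq4\gamma_1h_0,
\end{equation}
and then $a$ satisfying \eqref{eq: a}. None of these quantities depends on $n$ or $X$.

\begin{proof}[Proof of Proposition \ref{prop: index}]
Take $T$ large, and for each $k\in\{1,\dots,r\}$ let $s_k$ be the polynomial that Lemma \ref{lem: auxiliary} provides for $\varphi_k$. Choose $F'$ containing the roots of all the $s_k$. Let $\Omega\subset Y'(\bar\Q)$ be the union of the fibres above $b_1,\dots,b_M$. It has mass $M$, and we view $Q$ and the $\varphi_k$ as functions on it.

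\emph{Step 1: a point of small height which is often close to $Q$.}
Write $s_k=\lambda\prod_\alpha(z-\alpha)$, where the roots are repeated according to multiplicity, and let $v_y(s_k)$ be the least valuation of a coefficient of $s_k$. By Gauss's lemma
\begin{equation}\label{eq: Gauss}
v_y(s_k)=v_y(\lambda)+\sum_\alpha\min(0,v_y(\alpha)).
\end{equation}
We have $v_y(s_k)\geq0$ when $t(y)\neq\infty$. As $T$ is large, $v_y(s_k)\geq-2LT$ when $t(y)=\infty$. Integrating \eqref{eq: Gauss} gives
\begin{equation}\label{eq: roots}
\sum_\alpha\hg(\alpha)+\int_\Omega v_y(s_k)\leq2LT.
\end{equation}

For $y\in\Omega$ and a root $\alpha$ of $s_k$, put
\begin{equation*}
\omega_{k,\alpha}(y):=\min\bigl(1,\max(0,v_y(\alpha-\varphi_k(y)))\bigr).
\end{equation*}
Consider the Gauss valuation extending $v_y$ which gives $z-\varphi_k(y)$ the value $1$. On $s_k$ it is at least $T/2$, by the order of vanishing. By \eqref{eq: Gauss} it equals $v_y(s_k)+\sum_\alpha\omega_{k,\alpha}(y)$.

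By \eqref{eq: roots}, at most $T/8$ roots of $s_k$ have height greater than $16L$, and the subset of $\Omega$ on which $v_y(s_k)>T/4$ has mass at most $8L$. Since $8rL\leq M/2$, there is a subset of $\Omega$ of mass at least $M/2$ on which
\begin{equation*}
\sum_{\hg(\alpha)\leq16L}\omega_{k,\alpha}(y)\geq T/8\qquad\text{for all }k.
\end{equation*}
Multiply these $r$ inequalities and integrate. There are at most $(LT)^r$ tuples of roots, so one tuple $(\alpha_1,\dots,\alpha_r)$ satisfies
\begin{equation}\label{eq: tuple}
\hg(\alpha_k)\leq16L\ \text{ for all }k,\qquad\int_\Omega\omega\geq\eta M,\qquad\text{where }\omega:=\prod_k\omega_{k,\alpha_k}.
\end{equation}
Put $P:=(1:\alpha_1:\dots:\alpha_r)$. Then $\hg(P)\leq16rL$, and $v_y(\alpha_k-\varphi_k(y))\geq\omega(y)$ for all $k$ whenever $\omega(y)>0$.

\emph{Step 2: $P$ lies on $A$.}
Let $G$ be one of the chosen equations of $A$, and suppose that $G(P)\neq0$. For $y$ above $b_i$, the form $G$ vanishes at $(b_i,Q(y))$, and $v_y(t-b_i)=1\geq\omega(y)$. So $v_y(G(P))\geq\omega(y)$ whenever $\omega(y)>0$, and
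\begin{equation*}
\eta M\leq\int\max(0,v_y(G(P)))=\hg(G(P))\leq\gamma_1(1+16rL).
\end{equation*}
This contradicts \eqref{eq: M}. Hence $P\in A(F')$, and $x:=\iota^{-1}(P)$ is a point of $X(F')$.

\emph{Step 3: $x$ has few conjugates.}
Let $x^{(1)},\dots,x^{(\nu)}\in X(F')$ be the distinct conjugates of $x$ over $F$. For $\tau\in\Gal(F'/F)$ we have $\iota(\tau x)=\tau P+(\tau o-o)$, and $\tau o-o$ is a torsion point. So the points $\iota(x^{(l)})$ all have the same canonical height as $P$, and
\begin{equation*}
\hg(\iota(x^{(l)}))\leq h_0.
\end{equation*}

For $y\in\Omega$ above $b_i$, the point $x^{(l)}$ extends by properness to the completed local ring of $Y'_{\bar\Q}$ at $y$. Let $\omega_l(y)$ be the largest $\epsilon\in[0,1]$ such that this extension agrees, modulo the ideal $\{v_y\geq\epsilon\}$, with the constant map to $x_i$. For $0<\epsilon\leq1$, the map to $Y$ is constant modulo this ideal, because $Y\to U$ is \'etale. So the condition is equivalent to $\iota(x^{(l)})\equiv Q(y)$ modulo the same ideal. Thus for $x^{(l)}=x$ we have $\omega_l\geq\omega$. The points $x_i$ are rational, so $\Gal(F'/F)$ permutes the functions $\omega_l$ transitively, and \eqref{eq: tuple} gives
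\begin{equation}\label{eq: first moment}
\int_\Omega\omega_l\geq\eta M\qquad\text{for all }l.
\end{equation}

For $l\neq l'$, let $(\beta_j)$ and $(\beta'_j)$ be coordinates of the distinct points $\iota(x^{(l)})$ and $\iota(x^{(l')})$, and let $\beta''$ be a nonzero $2\times2$ minor formed from them. The function
\begin{equation*}
v_y(\beta'')-\min_jv_y(\beta_j)-\min_jv_y(\beta'_j)
\end{equation*}
is nonnegative everywhere, and on $\Omega$ it is at least $\min(\omega_l,\omega_{l'})$. Its integral is the sum of the heights of the two points. Hence
\begin{equation}\label{eq: second moment}
\int_\Omega\omega_l\omega_{l'}\leq2h_0.
\end{equation}
By \eqref{eq: first moment}, \eqref{eq: second moment} and the Cauchy--Schwarz inequality,
\begin{equation*}
(\nu\eta M)^2\leq M\int_\Omega\Bigl(\sum_l\omega_l\Bigr)^2\leq M(\nu M+2h_0\nu^2).
\end{equation*}
Since $2h_0\leq\eta^2M/2$ by \eqref{eq: M}, we conclude that $\nu\leq2\eta^{-2}=\nu_0$.
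\end{proof}

\begin{theorem}\label{thm: number fields}
Let $A$ be an abelian scheme over a smooth curve over a number field. Then $\mathrm{D}(A,p)$ holds for all but finitely many primes $p$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem: reduction} we may impose Assumption \ref{ass: Jacobian} and take $p\nmid\Delta(0)$. Let $b_1,\dots,b_M$ and $\nu_0$ be as in Proposition \ref{prop: index}, and let $m\geq1$ annihilate the cokernel in Lemma \ref{lem: interpolation}. Let $c$ be a discrete class, and choose $P_i\in A_{b_i}(\Q)$ with Kummer class $c_{b_i}$.

Let $n$ be a power of $p$ with $n^2\geq m^2\hat h(P_i)$ for all $i$. Let $X'_n$ and $X_n$ be the $n$-coverings attached to $c$ and $mc$ modulo $n$. Choose $x'_i\in X'_n(\Q)$ lifting $P_i$, and put $x_i:=\mu(x'_i)$. By \eqref{eq: pushout} we have $\pi(x_i)=mP_i$, so condition (1) of Proposition \ref{prop: index} holds.

Every closed fibre of $X'_n$ has a rational point, so Proposition \ref{prop: local section} gives $\sigma'\in X'_n(\Lambda[1/p])$. By the choice of $m$, there is $\varepsilon\in\cA(\Lambda)$ with $\varepsilon(b_i)=m(x'_i-\sigma'(b_i))$ for all $i$. Then $\sigma:=\mu(\sigma')+\varepsilon$ satisfies condition (2).

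Therefore $X_n$ has a point of degree at most $\nu_0$ over $F$, and $\nu_0!\,m\,[X'_n]=0$ in $\coh^1(F,A)$. This holds for all large $n$, so the image of $c$ in $T_p\coh^1(F,A)$ is torsion, hence zero. By \eqref{eq: Kummer}, $c\in A(F)\otimes\Z_p$.
\end{proof}

\section{The case of positive transcendence degree}\label{sec: trdeg}

In this section $k$ is transcendental over $\Q$. A discrete class then provides sections over curves in a model of $K$, and we extend them by means of the Lefschetz theorem on $(1,1)$-classes. We use repeatedly that a rational section of an abelian scheme over a smooth variety is everywhere defined \cite[\S8.4]{BLR}.

\begin{proposition}\label{prop: trdeg}
If $k$ is not a number field, then $\mathrm{D}(A,p)$ holds for every prime $p$.
\end{proposition}
\begin{proof}
Let $c$ be a discrete class, and let $k_0$ be the algebraic closure of $\Q$ in $k$. After shrinking, $C\to\Spec k$ is the generic fibre of a smooth morphism $W\to V$ of smooth affine geometrically connected $k_0$-varieties, and $A$ extends to $W$. Then $c\in\coh^1(\pi_1(W),T_pA)$. By \eqref{eq: Kummer}, it suffices to show that the image of $c$ in the cohomology of $V_pA:=T_pA\otimes\Q_p$ lies in $A(W)\otimes\Q_p$.

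Let $\Gamma\subset W$ be a general linear curve section defined over $k_0$. It is smooth, it is not contracted in $V$, and $\pi_1(\Gamma(\C))\to\pi_1(W(\C))$ is onto \cite[Part II, \S5.1]{GM}. Its generic point $\xi$ is a closed point of a fibre of $W\to V$. Lifting a uniformiser of that fibre at $\xi$, we obtain a locally closed integral subvariety $W'\subset W$ which contains $\xi$ and is \'etale over $V$. The generic point of $W'$ is a closed point of $C$. So $c|_{W'}$ is the Kummer class of a section, and hence so is $c|_\Gamma$. This is the only property of $c$ used below, and by corestriction we are now free to replace $k_0$ by a finite extension.

Let $\HH$ be the local system of rational first homology groups of the fibres of $A$. By the Leray spectral sequence, $\coh^1(W(\C),\HH)$ is the subspace of $\coh^2(A^\vee(\C),\Q(1))$ on which $[2]^*$ acts as $2$. It therefore carries a mixed Hodge structure \cite{Del}. Up to sign, the Kummer class of a section of $A$ corresponds to the first Chern class of the associated rigidified line bundle on the dual abelian scheme $A^\vee$. Let $N_W$ be the $\Q$-span of the classes of the sections over $W_\C$, and define $N_\Gamma$ likewise. The restriction
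\begin{equation*}
\operatorname{res}\colon\coh^1(W(\C),\HH)\lra\coh^1(\Gamma(\C),\HH)
\end{equation*}
is an injective morphism of mixed Hodge structures.

We claim that $\operatorname{res}^{-1}(N_\Gamma)=N_W$. By strictness, an element $u$ of the left side spans a Hodge substructure of type $(0,0)$. The weight zero part of $\coh^2(A^\vee(\C),\Q(1))$ is a quotient of the cohomology of a smooth projective compactification, and polarisable Hodge structures are semisimple. So $u$ lifts to a Hodge class on the compactification, and a nonzero multiple of $u$ is the class of a line bundle on $A^\vee$. This class is trivial on the fibres, so the line bundle defines a section of $A$. The class of the section differs from the multiple of $u$ by a pullback from $W$, which vanishes since $[2]^*$ acts trivially on it. This proves the claim.

It follows that the restriction of $c$ to $\pi_1(W_{\bar\Q})$ lies in $N_W\otimes\Q_p$. By spreading out and specialising, $N_W$ is spanned by sections defined over $\bar\Q$. Enlarge $k_0$ so that a spanning set is defined over $k_0$ and there is a point $x\in\Gamma(k_0)$. We can then subtract from $c$ an element of $A(W)\otimes\Q_p$ and obtain a class
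\begin{equation*}
c'\in\coh^1\bigl(k_0,(V_pA)^{\pi_1(W_{\bar\Q})}\bigr)=\coh^1(k_0,V_pA_0).
\end{equation*}
Here $A_0$ is the $K/k_0$-trace of $A$, and the equality follows from the Lang--N\'eron theorem. The specialisation $c'_x$ lies in $A_x(k_0)\otimes\Q_p$. The map $A_0\to A_x$ has a left inverse up to isogeny, so $c'\in A_0(k_0)\otimes\Q_p$, as required.
\end{proof}

\begin{theorem}\label{thm: main}
Let $k$ be a finitely generated extension of $\Q$, let $C$ be a smooth geometrically connected curve over $k$, and let $A\to C$ be an abelian scheme. Then $\dSel(A)=\kappa(A(K))$; equivalently, $\dSha(A)=0$.
\end{theorem}
\begin{proof}
Combine Lemma \ref{lem: one prime} with Theorem \ref{thm: number fields} and Proposition \ref{prop: trdeg}.
\end{proof}

\section{Application to the section conjecture}\label{sec: section}

Let $Z$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a finitely generated extension $K$ of $\Q$. The section conjecture for $Z$ asserts that $Z(K)$ is in bijection with the conjugacy classes of sections of $\pi_1(Z)\to G_K$. Injectivity is known. Sa\"idi and Tamagawa point out in the introduction of \cite{ST} that their conjecture implies the following result. For completeness we give the deduction, along the lines of \cite{Sai}.

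\begin{theorem}\label{thm: section}
If the section conjecture holds for all such curves over number fields, then it holds for all such curves over finitely generated extensions of $\Q$.
\end{theorem}
\begin{proof}
We use induction on the transcendence degree. Write $K=k(C)$, and suppose the conjecture is known over all finite extensions of $k$. By Tamagawa's limit argument \cite[Proposition 2.8]{Tam} and Faltings' finiteness theorem over $K$ \cite{FW}, it suffices to show that every curve $Z/K$ as above which admits a section $s$ has a rational point. After shrinking $C$, the curve $Z$ extends to a smooth projective family $\mathcal Z\to C$.

Let $b$ be a closed point of $C$, with decomposition group $D$ and inertia group $I\cong\hat\Z(1)$. The section gives a homomorphism $D\to\pi_1(\mathcal Z_b)$, and we claim that it kills $I$. Its image is the intersection of the open subgroups containing it. If $I$ were not killed, one of the corresponding covers $Z'\to\mathcal Z_b$ would give a nonzero $G_{k(b)}$-equivariant map from $\hat\Z(1)$ to the Tate module of the Jacobian of $Z'$. This is impossible for weight reasons. Hence $s$ induces a section of $\pi_1(\mathcal Z)\to\pi_1(C)$. By induction, its specialisation at $b$ comes from a point $z_b\in\mathcal Z_b(k(b))$.

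Let $J$ be the relative Jacobian, and let $\phi\colon\mathcal Z\to J$ be the finite morphism sending $z$ to $(2g-2)z$ minus the canonical class. The difference between $\phi_*s$ and the zero section is a class $c\in\coh^1(\pi_1(C),TJ)$ with $c_b=\kappa(\phi(z_b))$ for all $b$. By Theorem \ref{thm: main}, $c=\kappa(P)$ for some $P\in J(C)$, and so $P(b)=\phi(z_b)$. The finite $C$-scheme $\phi^{-1}(P)$ thus has a rational point in every closed fibre. By Hilbert's irreducibility theorem it has a $K$-point, and therefore $Z(K)\neq\emptyset$.
\end{proof}

\end{document}
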